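\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm}{Theorem}
\newtheorem*{thms}{Theorem*}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{lem1}{Lemma 1}
\newtheorem*{lem2}{Lemma 2}
\newtheorem*{cor}{Corollary}
\newtheorem*{cor1}{Corollary 1}
\newtheorem*{cor2}{Corollary 2}
\def\C{\mathbb C}\def\Gm{\mathbb G_m}\def\bH{\mathbf H}
\def\cE{\mathcal E}\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\cH{\mathcal H}\def\cG{\mathcal G}\def\cP{\mathcal P}
\def\fc{\mathfrak c}\def\fS{\mathfrak S}
\def\hG{\check G}\def\hH{\check H}\def\hT{\check T}\def\hM{\check M}
\def\tr{\operatorname{tr}}\def\Aut{\operatorname{Aut}}

\title{Transfer of the center and the local Langlands correspondence\\ for tame groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a local field of characteristic $p$, and $G$ a quasi--split reductive $F$--group. Suppose that $p$ divides neither the order of the Weyl group nor the degree of the splitting field. We prove that the semisimple parametrization of Genestier and Lafforgue lifts to a local Langlands correspondence for $G$. Every $L$--parameter, with or without monodromy, has a packet of the predicted cardinality, and the stable virtual characters have a basis indexed by the $L$--parameters. Hence the stable Bernstein center is the ring of functions on the variety of semisimple parameters. The proof shows that a large part of this ring commutes with ordinary and twisted endoscopic transfer, and then descends the correspondence along cyclic extensions by counting fixed points.
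\end{abstract}

\tableofcontents

\section*{Introduction}

\noindent{\bf 0.1.} --- Lemaire and Mishra \cite{LM} showed that, on the center of a depth zero principal series block, endoscopic transfer is given by morphisms of centers of Hecke algebras. Behind this stands a general conjecture \cite{Hai,BKV}: the stable part of the Bernstein center should be the ring of functions on Langlands parameters, and transfer should be linear over it. The first half of this conjecture is a form of the local Langlands correspondence. Here we use results in the direction of the second half to prove the correspondence.

Let $F$ be a local field of characteristic $p$. Genestier and Lafforgue \cite{GL} attach a semisimple parameter $\lambda_\pi:W_F\to{^LG}$ to each irreducible representation $\pi$ of $G(F)$. Their construction describes neither the image nor the fibers of this map.

\vskip2mm\noindent{\bf 0.2.} --- Call a connected reductive $F$--group $G$ {\it good} if it is quasi--split, splits over a Galois extension of degree prime to $p$, and has an absolute Weyl group $W$ of order prime to $p$. For an $L$--parameter $\varphi:W_F\times SL_2(\C)\to{^LG}$, let $\varphi^{\rm ss}$ be the associated semisimple parameter, $S_\varphi$ the centralizer of $\varphi$ in $\hG$, and $\fS_\varphi=\pi_0(S_\varphi/Z(\hG)^{\Gamma_F})$. We write $d(\pi)$ for the formal degree.

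\begin{thm}
Let $G$ be good. There is a map $\pi\mapsto\varphi_\pi$ from irreducible representations of $G(F)$ to $L$--parameters, with $\varphi_\pi^{\rm ss}=\lambda_\pi$, which is compatible with tempered induction and with the Langlands classification. Its fibers $\Pi_\varphi$ have the following properties.
\begin{enumerate}
\item[(i)] For every $\varphi$, we have $|\Pi_\varphi|=|{\rm Irr}(\fS_\varphi)|$.
\item[(ii)] The representation $\pi$ is tempered, resp. essentially square integrable, if and only if $\varphi_\pi$ is bounded, resp. discrete.
\item[(iii)] For $\varphi$ discrete, $\Theta_\varphi=\sum_{\pi\in\Pi_\varphi}d(\pi)\Theta_\pi$ is stable. The characters induced from the $\Theta_{\varphi_M}$, where $\varphi_M$ is a discrete parameter of a Levi subgroup $M$ and $(M,\varphi_M)$ is taken up to conjugacy, form a basis of the stable virtual characters of $G(F)$.
\item[(iv)] Let $G$ be semisimple and simply connected, and $\varphi$ discrete. Each conjugacy class $s$ in $\fS_\varphi$ gives an endoscopic group and a parameter $\varphi_s$ of it. On the elliptic set, the transfers of the $\Theta_{\varphi_s}$ form a basis of the span of the characters in $\Pi_\varphi$.
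\end{enumerate}
\end{thm}

\begin{cor}
The elements of the Bernstein center of $G(F)$ that preserve the functions with vanishing stable orbital integrals are exactly the regular functions on the variety of semisimple parameters.
\end{cor}

\noindent{\bf 0.3.} --- The closest earlier work is that of Cotner and Feng \cite{CF}, on which we rely. They compute $\lambda_\pi$ on inertia, and obtain finiteness of the fibers and surjectivity onto the inertial restrictions of irreducible parameters. Beuzart-Plessis, Harris and Thorne \cite{BHT} use base change to obtain surjectivity onto irreducible parameters, assuming a stable twisted trace formula over function fields. Gan, Harris and Sawin \cite{GHS} prove that $\lambda_\pi$ lifts to a bounded $L$--parameter when $\pi$ is tempered. Stability properties of the fibers are due to Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} for irreducible parameters, and to Hansen \cite{Han} in characteristic zero. These results leave open how many stable packets lie over a given parameter. The theorem says that there is exactly one.

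\vskip2mm\noindent{\bf 0.4.} --- Let $E/F$ be cyclic with generator $\sigma$, and suppose the theorem known over $E$. We count the $\sigma$--fixed representations of $G(E)$ with given parameter in two ways. Their number is the trace of $\sigma$ on a space of characters, and ordinary endoscopy over $E$ bounds it from above. It is also the dimension of a space of twisted characters, and twisted endoscopy bounds it from below in terms of stable characters over $F$. A finite group has as many conjugacy classes fixed by an automorphism as it has twisted conjugacy classes. So the two bounds agree once each parameter over $F$ has one packet, and there is no room for a second. The descent starts from the classification of unipotent representations.

The count requires transfer to respect parameters. We prove this by a local--global argument of the kind used in \cite{Hal,LM}. We compare kernels, so that only the elliptic regular part of the trace formula has to be stabilized.

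\vskip2mm\noindent{\bf 0.5.} --- Section 1 states the result on the transfer of the center, and reduces the theorem to an elliptic version, the theorem*. Section 2 proves the theorem*. Section 3 contains the global arguments.

\vskip2mm\noindent{\bf 0.6.} --- We do not construct a preferred bijection $\Pi_\varphi\simeq{\rm Irr}(\fS_\varphi)$, and we do not treat $p$--adic fields.

The references \cite{KS,MW} for endoscopy are written in characteristic zero. We take from them only the part about strongly regular elements: transfer factors, Fourier inversion on a stable class, and stabilization of the elliptic regular terms. The proofs of these rest on duality for complexes of tori and on the Galois cohomology of simply connected groups, both of which are available in characteristic $p$. For good groups and twists of order prime to $p$, all the isogenies involved are separable. We therefore use this part in characteristic $p$, as is done for ordinary endoscopy in \cite{LM}.

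\section{The main result and its reduction to the elliptic case}

A good group has a good $z$--extension, and the theorem for the extension implies it for the group. So all our groups are good with simply connected derived group. ``Regular'' means strongly regular semisimple. We fix an isomorphism $\C\simeq\overline{\mathbb Q}_\ell$.

\subsection{Parameters}\label{par}
A {\it parameter} is a semisimple parameter $\lambda:W_F\to{^LG}$, up to conjugacy. It comes from at most one essentially bounded $L$--parameter. We call $\lambda$ {\it discrete} if it comes from a discrete $L$--parameter, and {\it cuspidal} if it factors through no proper Levi subgroup. Let $\cZ(G)$ be the ring of regular functions on the variety of parameters. We use the following results.
\begin{enumerate}
\item[(1)] The map $\pi\mapsto\lambda_\pi$ is the usual one for tori. It is compatible with parabolic induction, twists, central characters, restriction of scalars, and morphisms inducing isomorphisms of adjoint groups. Each $z\in\cZ(G)$ gives an element of the Bernstein center, acting on $\pi$ by $z(\lambda_\pi)$ \cite{GL,FS,LH}.
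\item[(2)] A cuspidal automorphic representation over a function field has a semisimple global parameter \cite{VL}. After semisimplification, its restriction at any place is the parameter of the local component \cite{GL,LH}.
\item[(3)] The fibers of $\pi\mapsto\lambda_\pi$ are finite. Every cuspidal parameter agrees on the inertia group $I_F$ with some $\lambda_\pi$ \cite[II, 1.1]{CF}.
\item[(4)] For $\pi$ supercuspidal, $\lambda_\pi|_{I_F}$ is the inertial parameter attached to its Yu datum \cite[II, 1.1]{CF}. In particular it extends to a parameter factoring through $^LT\to{^LG}$, for an elliptic maximal torus $T$. For $G$ split, it follows that an irreducible $\pi$ is unipotent if and only if $\lambda_\pi$ is unramified.
\end{enumerate}

\subsection{Elliptic characters}\label{ell}
A test function is {\it elliptic} if it is supported on elliptic regular elements. It is {\it cuspidal} if its trace on every properly induced representation is zero, and {\it unstable} if its stable regular orbital integrals are zero. Elliptic functions are cuspidal.

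Let $\Xi$ be a lattice in $A_G(F)$, where $A_G$ is the split center. We also allow test functions that transform by a character of $\Xi$ and have compact support modulo $\Xi$. Fourier inversion on $\Xi$ passes between the two kinds. The following facts hold in any characteristic, also for twisted spaces \cite{BDK,HL}.
\begin{enumerate}
\item[(1)] The traces of a function determine its orbital integrals. A cuspidal function has zero non--elliptic regular orbital integrals. If it is $\Xi$--equivariant, it has non--zero trace on only finitely many irreducible representations. A virtual character vanishing on all cuspidal functions is a combination of properly induced characters.
\end{enumerate}

For local integrability in positive characteristic, see also \cite{T}. We prove the case we need.

\begin{lem1}
The character $\Theta_\pi$ is integrable near any element $g$ that fixes a point $o$ of the reduced building.
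\end{lem1}

\begin{proof}
Let $K_m$ be the Moy--Prasad group of depth $m\geq1$ at $o$, and $e_m$ its idempotent. On $\Omega=gK_1$ put $\Theta_m(\gamma)=\tr\pi(\gamma e_m)$. Let $B_m\subset\Omega$ be the set where the Weyl discriminant satisfies $|D|\leq q^{-cm}$, for a small $c>0$. We use two results of \cite{MS}, valid for large $m$. First, $\Theta_\pi$ is constant on $\gamma K_m$ if $\gamma\notin B_m$. Second, on $K_m$--biinvariant functions supported in $\Omega$, it is represented by a function whose value at $\gamma$ is $O(1)$ times the number of $\gamma$--stable facets at distance $O(m)$ from $o$. Hence
$$
\|\Theta_{m+1}-\Theta_m\|_{L^1(\Omega)}\ll\sum_{\mathfrak f}{\rm vol}(B_m\cap G_{\mathfrak f}),
$$
where $\mathfrak f$ runs over these facets and $G_{\mathfrak f}$ is the stabilizer. The number of $K_1$--orbits of such facets is polynomial in $m$. Each orbit contributes a constant times the relative measure of $B_m$ in $\Omega\cap G_{\mathfrak f}$. It suffices to bound this measure by $Cq^{-\epsilon m}$, uniformly in $\mathfrak f$.

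Otherwise there is a sequence $\mathfrak f_n$ with no such bound on any subsequence. By the Cartan decomposition, we may assume that $\mathfrak f_n$ stays at bounded distance from $k_na_no$. Here $k_n$ is bounded, and $a_n\in A_M(F)$ moves away from all walls in the chamber of a parabolic subgroup with Levi component $M$. The sets $k_n^{-1}(\Omega\cap G_{\mathfrak f_n})k_n$ are right invariant under a fixed compact open subgroup $J\subset M(F)$. They remain bounded after conjugation by $a_n^{-1}$, so their limit points lie in a parabolic subgroup $P(F)$ with Levi component $M$. For $\gamma\in P(F)$, the function $j\mapsto D(\gamma j)$ is not zero on $J$. So, for large $n$, its supremum is bounded below uniformly for $\gamma$ in these sets. These functions lie in a finite dimensional space of polynomials. Weierstrass preparation then gives a uniform estimate ${\rm vol}\{j:|D(\gamma j)|\leq\eta\}\ll\eta^{\epsilon}$, a contradiction.
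\end{proof}

By the abstract Selberg principle \cite{CH}, a cuspidal function has the same traces as a function supported on elements as in lemma 1. The Weyl integration formula and (1) now give:
\begin{enumerate}
\item[(2)] For $f$ cuspidal, $\tr\pi(f)$ is the integral of $\Theta_\pi$ against the elliptic orbital integrals of $f$. A virtual character vanishes on the elliptic regular set if and only if it is a combination of properly induced characters.
\end{enumerate}
For a set $\fc$ of parameters, let $R(G,\fc)$ be the complex span of the $\Theta_\pi$ with $\lambda_\pi\in\fc$. Let $\cE(G,\fc)$ be its restriction to the elliptic regular set, and $\cS(G,\fc)\subset\cE(G,\fc)$ the subspace of stable functions. By (2), $\cE(G,\fc)$ is the direct sum of the $\cE(G,\lambda)$ for $\lambda\in\fc$.

\begin{lem2}
If $f$ is unstable, then $f(1)=0$.
\end{lem2}

\begin{proof}
We follow \cite{K2}. The prime $p$ is very good for $G$. So there is an equivariant map to the Lie algebra which is \'etale at $1$ \cite{BR}, there are finitely many nilpotent orbits, and their orbital integrals converge \cite{McN}. This gives the Shalika germ expansion, with homogeneous germs. On an elliptic torus, the term of degree zero in the stable orbital integral is $\Gamma(\gamma)f(1)$. The Euler--Poincar\'e function has constant non--zero elliptic orbital integrals, so $\Gamma\neq0$.
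\end{proof}

\subsection{Three kinds of endoscopy}\label{endo}
Let $E/F$ be cyclic, of degree $1$ or of prime degree different from $p$. Put
$$
Y=\ker\bigl[H^1(W_F,Z(\hG))\to H^1(W_E,Z(\hG))\bigr].
$$
This is a finite group of characters of $G(F)$. We consider three kinds of operation $\tau$ on the irreducible representations of a group $G'(F)$:
\begin{itemize}
\item $\tau=1$ and $G'=G$;
\item $\tau$ is the twist by some $\omega\in Y$, and $G'=G$;
\item $\tau$ is a generator $\sigma$ of ${\rm Gal}(E/F)$, and $G'={\rm Res}_{E/F}G$.
\end{itemize}
Let $\theta$ be the automorphism of $G'$ given by $\sigma$ in the third case, and the identity otherwise. Let $a$ be a cocycle of ${\rm Gal}(E/F)$ representing $\omega$ in the second case, and $a=1$ otherwise. Each $\tau$--fixed representation has a twisted character on $G'(F)\theta$, defined up to a scalar. For a set $\fc$ of parameters of $G'$, the restrictions of these characters to the elliptic regular set span a space $\cE^\tau(G,\fc)$. The Levi subspaces are indexed by the Levi subgroups $M$ of $G$, with the usual Weyl groups $W(M)$.

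An endoscopic datum $\bH$ consists of a semisimple $\tilde s\in\hG'\check\theta$ and a subgroup $\cH\subset{^LG'}$. This subgroup is a split extension of $W_F$ by the connected centralizer $\hH$ of $\tilde s$, and $\tilde sh\tilde s^{-1}=a(h)h$ for $h\in\cH$. Data are taken up to conjugacy and up to multiplying $\tilde s$ by $Z(\hG')^{\Gamma_F}$. The endoscopic group $H$ is good. We choose a good $z$--extension and unitary auxiliary data, and suppress them from the notation. Thus a representation of $H$ means one of the $z$--extension with the prescribed central character, and its parameter has values in $\cH$. For $z\in\cZ(G')$, let $z^\bH$ be the pull--back of $z$ to these parameters.

We use Whittaker normalized transfer factors, and the following facts \cite[5]{KS}, \cite[I.2, I.4]{MW}.
\begin{enumerate}
\item[(1)] Transfer is an isomorphism from the direct sum, over the elliptic $\bH$, of the $\Aut(\bH)$--invariant stable functions on the elliptic $G$--regular set of $H$, onto the twisted class functions on the elliptic regular set of $G'(F)\theta$. Dually, an elliptic $f$ has elliptic transfers $f^\bH$, and these can be prescribed subject to invariance.
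\item[(2)] Isomorphisms of data, and pinned automorphisms of $G$, preserve the transfer factors. They act on functions through isomorphisms of groups and twists by characters. So they permute the irreducible characters, compatibly with parameters and formal degrees.
\end{enumerate}
We apply (2) to $W(M)$ as well, which acts on $M$ by pinned automorphisms. For $\tau=\sigma$, the {\it principal} datum has $\tilde s=\check\theta$, with $\cH={^LG}$ embedded diagonally. Its automorphisms lie in $\hG Z(\hG')$, and they act as the twists by the elements of $Y$.

Let $\cZ_E\subset\cZ(G')$ be the algebra generated by the functions
$$
z_{w,V}:\lambda\mapsto\tr(\lambda(w)\,|\,V),\qquad w\in W_E,
$$
where $V$ is an algebraic representation of the finite Galois form of $^L(G_E)$. In the third case we view $\lambda$ as a parameter of $G_E$. A {\it class} is a common fiber of the functions in $\cZ_E$. Classes are finite. Indeed, a conjugacy class of semisimple homomorphisms to $GL(V)$, with $V$ faithful, meets finitely many $\hG$--classes, and a parameter over $E$ has finitely many extensions to $W_F$.

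For $\tau=1$, a {\it fine class} is a common fiber of $\cZ_F$ and $\cZ(G_{\rm sc})$. Its members are twists of each other by characters of $G(F)$. The inverse image of a set $\fc$ among the parameters of a Levi subgroup or an endoscopic group is again written $\fc$.

\subsection{Transfer of the center}\label{center}
The next proposition is proved in section 3, using only \ref{par}--\ref{endo}.

\begin{prop}
Let $f$ be elliptic, with elliptic transfers $f^\bH$. Then $z*f$ and $z^\bH*f^\bH$ have matching elliptic orbital integrals in each of the following cases:
\begin{enumerate}
\item[(i)] $z\in\cZ_E$;
\item[(ii)] $\tau=1$, $G$ is a Levi subgroup of a good group $G^+$, and $z$ comes from $\cZ(G^+_{\rm sc})$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(iii)] if $f$ is any unstable function on $G(F)$ and $z\in\cZ(G)$, then $z*f$ is unstable.
\end{enumerate}
\end{prop}

Let $\Pi_2(\lambda)$ be the set of essentially square integrable representations with parameter $\lambda$, and put $\Theta_\lambda=\sum_{\pi\in\Pi_2(\lambda)}d(\pi)\Theta_\pi$.

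\begin{cor1}
The character $\Theta_\lambda$ is stable. If $\Pi_2(\lambda)\neq\emptyset$, it gives a non--zero element of $\cS(G,\lambda)$. We have $\cS(G,\fc)=\bigoplus_{\lambda\in\fc}\cS(G,\lambda)$.
\end{cor1}

\begin{proof}
After a twist, the central character is unitary. Let $f$ be unstable and $\Xi$--equivariant. By (iii) and lemma 2 of \ref{ell}, $(z*f)(1)=0$ for all $z$. By the Plancherel formula and Stone--Weierstrass, the image of the measure $\tr\pi(f)\,d\pi$ on the space of parameters is zero. Its atom at $\lambda$ is $\Theta_\lambda(f)$, which proves stability. Discrete series are linearly independent modulo induced characters, so the second assertion follows from \ref{ell}.(2). The third follows from (iii) and \ref{ell}.(2).
\end{proof}

\begin{cor2}
Let $\fc$ be a class or a fine class, and $M$ a Levi subgroup. Transfer gives an injection
$$
\bigoplus_{\bH}\cS(H,\fc)^{\Aut(\bH)}\longrightarrow\cE^\tau(M,\fc),
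$$
where $\bH$ runs over the elliptic data for $M$. It is bijective if $\tau=1$.
\end{cor2}

\begin{proof}
We work with functions equivariant under a lattice in $A_M(F)$. Given finitely many cuspidal functions, there is an $e$ in the algebra defining $\fc$ that equals $1$ on $\fc$ and $0$ on the other parameters where they have a non--zero trace.

Let $\Theta\in\cS(H,\fc)$, and let $f$ be elliptic and orthogonal to $\cE^\tau(M,\fc)$. Then $e*f$ has zero traces, hence zero orbital integrals. By the proposition, $e^\bH*f^\bH$ is unstable, so $\Theta(f^\bH)=\Theta(e^\bH*f^\bH)=0$. As $\cE^\tau(M,\fc)$ is finite dimensional, it contains the transfer of $\Theta$. Injectivity is \ref{endo}.(1).

Now let $\tau=1$, and let $X\in\cE(M,\fc)$ have components $X_\bH$. Let $b$ be an elliptic function on $H$, with $M$--regular support and orthogonal to $\cE(H,\fc)$. Choose an elliptic $f$ whose transfer to $\bH$ is the $\Aut(\bH)$--average of $b$, and whose other transfers are zero. By the proposition, all transfers of $e*f$ vanish, so its orbital integrals vanish. Thus $X_\bH(b)=X(f)=X(e*f)=0$. Hence $X_\bH\in\cE(H,\fc)$.
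\end{proof}

\subsection{Pairs and triples}\label{pairs}
For an $L$--parameter $\varphi$ of $G'$, put
$$
S^\tau_\varphi=\{\tilde s\in\hG'\check\theta:\tilde s\varphi\tilde s^{-1}=a\varphi\},\qquad
\fS^\tau_\varphi=\pi_0(S_\varphi^\tau/Z(\hG')^{\Gamma_F}).
$$
Let $\cP^\tau(\fc)$ be the set of conjugacy classes of pairs $(\varphi,x)$, with $\varphi^{\rm ss}\in\fc$ and $x\in\fS^\tau_\varphi$. Let $\cP(\fc)$ be the analogous set with $x\in\fS_\varphi$.

\begin{lem}
{\rm(i)} If $\fc$ is $\tau$--stable, then $|\cP^\tau(\fc)|$ is the number of fixed points of $\tau$ on $\cP(\fc)$.

{\rm(ii)} The set $\cP^\tau(\fc)$ is naturally in bijection with the isomorphism classes of triples $(M,\bH,\lambda_H)$, where $\bH$ is an elliptic datum for $(M,\tau)$ and $\lambda_H\in\fc$ is a discrete parameter of $H$.
\end{lem}

\begin{proof}
The class of $\varphi$ is fixed if and only if $\fS_\varphi^\tau\neq\emptyset$. This set is then a coset of $\fS_\varphi$. Counting commuting pairs in $\fS_\varphi\times\fS^\tau_\varphi$ shows that the number of $\fS_\varphi$--orbits in the coset equals the number of conjugacy classes of $\fS_\varphi$ that it preserves. This is (i).

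Part (ii) is Arthur's correspondence between endoscopic parameters and centralizers. Given $(\varphi,x)$, choose a semisimple $\tilde s$ above $x$ whose connected centralizer $C$ in $S_\varphi$ is a torus. Any other choice is conjugate to an element of $\tilde sCZ(\hG')^{\Gamma_F}$, by Steinberg's conjugacy theorem. The centralizer of $C$ is dual to a Levi subspace. In it, $(\varphi,\tilde s)$ defines an elliptic datum for which $\varphi$ is discrete.

Conversely, start from a triple and multiply $\tilde s$ by a generic element of the identity component of $Z(\hM')^{\Gamma_F,\check\theta}$. We obtain $(\varphi,\tilde s)$ of the above kind. The component $x$ is well defined because $Z(\hM')^{\Gamma_F}/Z(\hG')^{\Gamma_F}$ is connected.
\end{proof}

Let $N^\tau(\fc)$ be the number of $\tau$--fixed irreducible representations with parameter in $\fc$. Put
$$
V^\tau(\fc)=\bigoplus_M\Bigl(\bigoplus_\bH\cS(H,\fc)^{\Aut(\bH)}\Bigr)^{W(M)},
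$$
where $M$ runs over the conjugacy classes of Levi subgroups. We omit $\tau$ when it is $1$.

A twisted character induced from $M$ vanishes on the regular elements that are not conjugate into the corresponding Levi subspace. On the elliptic elements of that subspace it is, up to a discriminant, the sum of the $W(M)$--conjugates of the inducing character. Filtering by the corank of $M$, we deduce from corollary 2 of \ref{center} and from \ref{ell}.(2):
\begin{enumerate}
\item[(1)] $N^\tau(\fc)\geq\dim V^\tau(\fc)$;
\item[(2)] $R(G,\fc)$ has a natural filtration with associated graded space $V(\fc)$.
\end{enumerate}
The space $V^\tau(\fc)$ is a sum over all triples $(M,\bH,\lambda_H)$, with $\lambda_H$ not necessarily discrete. The summand of a triple is the space of invariants of its stabilizer in $\cS(H,\lambda_H)$. By \ref{endo}.(2):
\begin{enumerate}
\item[(3)] this summand contains $\Theta_{\lambda_H}$.
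\end{enumerate}

\subsection{Reduction to the theorem*}\label{red}
\begin{thms}
If $\lambda$ is discrete, then $\Pi_2(\lambda)\neq\emptyset$ and $\dim\cS(G,\lambda)=1$. Otherwise $\cS(G,\lambda)=0$.
\end{thms}

Assume this for all good groups. By corollary 1 of \ref{center}, $\Pi_2(\lambda)\neq\emptyset$ exactly when $\lambda$ is discrete. This defines $\varphi_\pi$ for essentially square integrable $\pi$. We extend the map by tempered induction and the Langlands classification, and (ii) of the theorem follows. The characters in (iii) are stable. By \ref{pairs}.(2), their leading terms form a basis of the stable part of the graded space, which proves (iii).

By \ref{pairs}, $N(\fc)=|\cP(\fc)|$ for each fine class $\fc$. The members of $\fc$ are twists of each other, so
$$
N(\lambda)=|\cP(\lambda)|=\sum_{\varphi^{\rm ss}=\lambda}|{\rm Irr}(\fS_\varphi)|.
$$
If $\varphi$ is not essentially bounded, its packet and its component group are those of a parameter of a proper Levi subgroup, and (i) holds by induction. At most one $\varphi$ remains, and (i) follows for it by subtraction.

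If $G=G_{\rm sc}$, fine classes are singletons, and (iv) is corollary 2 of \ref{center}.

For the corollary of 0.2, one inclusion is (iii) of the proposition of \ref{center}. Conversely, suppose that $z$ preserves unstable functions. Apply it to the character induced from $\Theta_{\lambda_M}$, with $\lambda_M$ cuspidal. By (iii) of the theorem, the result is a multiple of this character. So $z$ is constant on the fibers of $\pi\mapsto\lambda_\pi$. Each component of the variety of parameters is normal, and is the image of a Bernstein component under a finite map. Hence $z\in\cZ(G)$.

\section{Proof of the theorem* (assuming the transfer of the center)}

\subsection{Existence}\label{exist}
\begin{prop}
If $\lambda$ is discrete, then $\Pi_2(\lambda)\neq\emptyset$.
\end{prop}

\begin{proof}
We use induction on $\dim G_{\rm der}$. Suppose first that $\lambda$ is cuspidal. It suffices to find any representation with this parameter. Two lifts of a parameter of $G_{\rm sc}$ differ by a character twist, so we may assume $G=G_{\rm sc}$.

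If $S_\lambda\neq1$, then $\lambda$ comes from a cuspidal parameter $\lambda_H$ of a proper elliptic endoscopic group. By induction and \ref{endo}.(2), the $\Aut(\bH)$--average of $\Theta_{\lambda_H}$ is not zero. By corollary 2 of \ref{center}, its transfer is a non--zero element of $\cE(G,\lambda)$.

If $S_\lambda=1$, a Frobenius element acts on $C=Z_{\hG}(\lambda(I_F))$ with no non--trivial fixed point. By the Lang--Steinberg theorem, the map $c\mapsto c^{-1}{\rm Fr}(c)$ is surjective on $C^\circ$. It is therefore bijective on $\pi_0(C)$, and surjective on $C$. So all extensions of $\lambda|_{I_F}$ to $W_F$ are conjugate, and \ref{par}.(3) applies.

In general, $\lambda$ comes from a cuspidal parameter of a Levi subgroup $L$. This is the parameter of a supercuspidal representation $\pi_L$. By \cite{GLo}, the Harish-Chandra $\mu$--function of the unramified twists of $\pi_L$ is, up to a constant, the Galois factor $\gamma(0,\check{\mathfrak g}/\check{\mathfrak l})$. Let $\varphi$ be discrete with $\varphi^{\rm ss}=\lambda$, and let $\bigoplus_i\mathfrak d_i$ be the grading of $\check{\mathfrak g}^{\varphi(W_F)}$ defined by $SL_2$. The order of the pole of $\mu$ at $\pi_L$ is
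$$
\dim\mathfrak d_2-(\dim\mathfrak d_0-\dim A_L)=\dim A_L-\dim A_G,
$$
since $\varphi$ is discrete. By Heiermann's criterion \cite{Hei}, a pole of this order implies that the representation induced from $\pi_L$ has an essentially square integrable subquotient.
\end{proof}

Write $\fc_{\rm d}$ for the set of discrete parameters in a finite set $\fc$. By the proposition, the theorem* for all $\lambda\in\fc$ is equivalent to
$$
\dim\cS(G,\fc)\leq|\fc_{\rm d}|.\leqno(1)
$$
From now on we assume the theorem*, over all local fields of characteristic $p$, for the groups whose derived group has smaller dimension than that of $G$.

\subsection{Descent along a cyclic extension}\label{desc}
\begin{prop}
Let $E/F$ be cyclic of prime degree different from $p$. Let $\fc_E$ be a $\sigma$--stable class of parameters of $G_E$, and $\fc$ the set of parameters of $G$ restricting into it. If the theorem* holds on $\fc_E$, then it holds on $\fc$.
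\end{prop}

\begin{proof}
By hypothesis, $V(\fc_E)$ is a sum of lines indexed by $\cP(\fc_E)$. The operator $\sigma$ has finite order and permutes the lines as it permutes their indices. By \ref{pairs}.(2) and (i) of the lemma of \ref{pairs},
$$
N^\sigma(\fc_E)=\tr(\sigma\,|\,R(G_E,\fc_E))\leq|\cP^\sigma(\fc_E)|.
$$
By \ref{exist} and \ref{pairs}.(3), every element of $\cP^\sigma(\fc_E)$ contributes at least one dimension to $V^\sigma(\fc_E)$. The principal datum contributes the space $\cS(G,\fc)^Y$, and it accounts for $|\fc_{\rm d}/Y|$ elements of $\cP^\sigma(\fc_E)$. So \ref{pairs}.(1) gives
$$
N^\sigma(\fc_E)\geq|\cP^\sigma(\fc_E)|-|\fc_{\rm d}/Y|+\dim\cS(G,\fc)^Y.
$$
Therefore
$$
\dim\cS(G,\fc)^Y\leq|\fc_{\rm d}/Y|.\leqno(1)
$$

To remove the invariants, let $\omega\in Y$. The space $V(\fc)$ is the sum of $\cS(G,\fc)$ and of lines indexed by $\cP(\fc)\smallsetminus\fc_{\rm d}$. The twist by $\omega$ preserves $|\cP^\omega(\fc)|-|\fc_{\rm d}^\omega|$ of these lines. Using \ref{exist} and \ref{pairs} again, we get
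$$
|\cP^\omega(\fc)|\leq N^\omega(\fc)\leq{\rm Re}\tr(\omega\,|\,\cS(G,\fc))+|\cP^\omega(\fc)|-|\fc_{\rm d}^\omega|.
$$
Thus
$$
{\rm Re}\tr(\omega\,|\,\cS(G,\fc))-|\fc_{\rm d}^\omega|\geq0.\leqno(2)
$$
By (1), the average over $Y$ of the left hand side of (2) is at most $0$. So every term is zero. The term $\omega=1$ gives \ref{exist}.(1).
\end{proof}

\subsection{Reduced parameters}\label{base}
Suppose that $G$ is split and that $\lambda(I_F)$ has order prime to $|W|$. A finite subgroup of $\hG$ of such order lies in a maximal torus, and its centralizer is a Levi subgroup $\hM$. We call $\lambda$ {\it reduced} if moreover $\lambda(W_F)\subset\hM$, that is, if $\lambda$ has abelian image.

\begin{prop}
The theorem* holds for reduced parameters.
\end{prop}

\begin{proof}
Suppose first that a reduced $\lambda$ is the parameter of a supercuspidal representation. By \ref{par}.(4), $\lambda|_{I_F}$ has an extension $\lambda'$ factoring through $^LT$, with $T$ elliptic. The condition on the order gives $\lambda(I_F)\subset\hT$, so $\hT\subset\hM$. Two extensions of $\lambda|_{I_F}$ differ by an element of $\hM$, so $\lambda'(W_F)\subset\hM$. Then $Z(\hM)$ lies in the Galois invariants of $\hT$. As $T$ is elliptic, $\hM=\hG$.

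Now let $\hM\neq\hG$. Then $\lambda$ is not discrete. Let $(L,\pi_L)$ be the cuspidal support of a representation with parameter $\lambda$. By the previous paragraph, $\lambda(I_F)\subset Z(\check L)$, so we may assume $L\subset M$. An element of $W(L)$ fixing the inertial class of $\pi_L$ fixes $\lambda|_{I_F}$, and hence comes from $M$. By \cite{R}, induction from $M$ is then an equivalence onto this Bernstein block. So $\cE(G,\lambda)=0$.

If $\hM=\hG$, a twist makes $\lambda$ unramified with values in $\hG_{\rm der}$. Let $\mathfrak u$ be the set of all such parameters. It is a union of classes, and $\mathfrak u_{\rm d}$ is finite. By \ref{par}.(4), $\cE(G,\mathfrak u)$ is the elliptic space of the unipotent representations that are trivial on $A_G(F)$.

We compute its dimension from the classification of Lusztig and Solleveld \cite{So}, which we need not compare with $\pi\mapsto\lambda_\pi$. It indexes the tempered unipotent representations by pairs $(\varphi,\rho)$, with $\varphi$ unramified and bounded and $\rho\in{\rm Irr}(\fS_\varphi)$. It is compatible with the character of $A_G(F)$, and turns parabolic induction into induction of component groups. So $\dim\cE(G,\mathfrak u)$ is the number of pairs $(\varphi,x)\in\cP(\mathfrak u)$ that come from no proper Levi subgroup. These correspond to the triples $(G,\bH,\lambda_H)$. In corollary 2 of \ref{center}, the proper data $\bH$ contribute exactly one dimension for each of their triples. What remains is $\dim\cS(G,\mathfrak u)=|\mathfrak u_{\rm d}|$.
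\end{proof}

\subsection{End of the proof}
Let $\lambda$ be any parameter. First pass to the splitting field of $G$. Then adjoin the $e$--th roots of unity and an $e$--th root of a uniformizer, where $e$ is the part of $|\lambda(I)|$ made of primes dividing $|W|$. Finally take the unramified extension of degree $|W|$. Over the resulting field $F'$, the parameter is reduced.

The primes dividing $|W|$ form an initial segment of the primes, so they are all less than $p$. Hence $F'/F$ is a tower of cyclic extensions of prime degrees different from $p$. Parameters in one class have the same kernel, so the condition ``reduced over $F'$'' is constant on classes at each stage. By \ref{base} and \ref{desc}, the theorem* holds at each stage for all parameters satisfying this condition. In particular it holds for $\lambda$.\hfill$\square$

\section{Transfer of the center}

We now prove the proposition of \ref{center}.

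\subsection{The global situation}\label{glob}
Write $F=k(\!(t)\!)$. The groups, their maximal tori, the extension $E$ and the endoscopic data are all tame. The auxiliary data may be chosen tame too, since $W_F$ splits over its tame quotient. This quotient is also the tame Weil group of $\Gm$ over $k$. So all these objects extend to $k(t)$, unramified outside $0$ and $\infty$.

We pull them back to a finite separable extension $\dot F$ of $k(t)$ in which $0$ splits completely into at least five places, among them $v,w,w_1,w_2$. At each of these places we recover the local situation. Let $\dot E/\dot F$ correspond to $E/F$. Let $K/\dot F$ be a Galois extension, obtained in the same way, that splits the objects under consideration. Its group $\Gamma$ is the decomposition group at every place above $0$. By Tate--Nakayama duality, a quasi--split group split by $K$ then has weak approximation at any finite set of places that omits one place above $0$.

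\subsection{The elliptic regular terms}\label{stab}
Let $f=\prod_yf_y$ be an adelic test function on $G'\theta$. We assume that $f_v$ is equivariant for a unitary character of $\Xi$, and that $f_w$ is elliptic. Outside a finite set $S$ containing the places above $0$ and $\infty$, we take $f_y$ spherical, and equal to the unit if $y$ does not split in $\dot E$. Let $J(f)$ be the integral of the automorphic kernel of $f$ along the twisted diagonal, against $\omega$, modulo the split center. It is a finite sum of elliptic regular orbital integrals.

The fundamental lemma holds at each $y\notin S$. At a split place it is the ordinary one, which holds in characteristic $p$ by \cite{BI}. At an inert place only the unit is needed. For $\tau=\sigma$ it reduces to the ordinary lemma by \cite{K1}. For $\tau=\omega$ it is the ordinary lemma for $G\times_D{\rm Res}_{\dot E/\dot F}D$, where $D=G/G_{\rm der}$, since $\omega$ becomes trivial on this group.

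Suppose that the $f_y$ for $y\in S$ have transfers. This is the case if they have regular support. Choose the $f_w^\bH$ elliptic, with orbital integrals constant on stable classes. Then $J^H(f^\bH)$ equals its stable part, and the stabilization of \cite[6, 7]{KS} reads
$$
J(f)=\sum_\bH\iota(\bH)\,J^H(f^\bH).\leqno(1)
$$
The sum is over the finitely many elliptic global data unramified outside $S$.

Now let $f_v$ be elliptic and $z\in\cZ(G')$. Let $\Phi_{z,\bH}$ be the difference between the endoscopic orbital integrals of $z*f_v$ and the stable orbital integrals of $z^\bH*f_v^\bH$. It is locally constant and $\Aut(\bH)$--invariant. We must prove that it vanishes. Consider the identity
$$
J(z*f)=\sum_\bH\iota(\bH)\,J^H(z^\bH*f^\bH),\leqno(2)
$$
where $z$ acts at $v$. Both sides are sums over isomorphism classes of global pairs $(\bH,\gamma)$.

Fix such a pair, with $\gamma$ elliptic at $v$ and $w$, and a norm at every place. Choose the $f_y$ for $y\neq v$ so that the stable orbital integral of $f_y^\bH$ at $\gamma$ is not zero. The unit has this property at almost all places, and elsewhere a function with regular support will do. Shrinking the support of $f_w$ leaves a single rational stable class. By \ref{endo}.(1), we may also arrange that $f_w$ has a non--zero $\kappa$--orbital integral on this class only for the $\kappa$ attached to $(\bH,\gamma)$. The global $\kappa$ is determined by its localization at $w$. For $\tau=1$ this follows from ellipticity at $w$. For $\tau\neq1$ we will use only tori split by $K$, for which it follows because $\Gamma$ is the decomposition group at $w$. Thus a single pair contributes, and:
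\begin{enumerate}
\item[(3)] for this choice of $f$, the identity (2) implies $\Phi_{z,\bH}(\gamma)=0$.
\end{enumerate}

\subsection{Proof of (i)}\label{i}
Let $\gamma_0\in H(F)$ be an elliptic $G$--regular norm, with centralizer $T$. Globalize $T$ as in \ref{glob}. We first approximate $\gamma_0$ by an element $\gamma\in T(\dot F)$ that is a norm everywhere.

If $\theta=1$, every element is a norm and weak approximation suffices. If $\tau=\sigma$, put $T'={\rm Res}_{\dot E/\dot F}T$. At each place, the norms form the image of $H^1(T'_{\rm sc}\xrightarrow{1-\theta}T')$, because $H^1(G'_{\rm sc})$ is trivial. Embed $T'_{\rm sc}$ in an induced torus $Q$ split by $K$, and put $U=(Q\times T')/T'_{\rm sc}$. Since $H^1(Q)=0$, the norms are the images of the rational points of the torus $U$. So weak approximation for $U$ gives $\gamma$. Fix $f$ as in \ref{stab}.(3).

Consider the $L^2$--spectra of $G'$ and of the finitely many $H$, at the levels of $f$ and of the $f^\bH$. By the spectral decomposition \cite{MW0}, every representation occurring there is a subquotient of one induced from $\Pi\otimes\chi$. Here $\Pi$ belongs to a finite set of cuspidal representations of Levi subgroups, and $\chi$ is an unramified twist. Let $\rho_\Pi$ be a global parameter of $\Pi$, composed with the map to $^LG'$. For $V$ as in \ref{endo} and $g\in W_{\dot E}$ of degree $n$, we have
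$$
\tr\bigl((\rho_\Pi\chi)(g)\,|\,V\bigr)=\sum_\mu\mu(\chi)^n\tr\bigl(\rho_\Pi(g)\,|\,V_\mu\bigr),\leqno(1)
$$
where the $V_\mu$ are the weight spaces of the twisting torus.

Let $\mathbb V$ be the direct sum of all these $V_\mu$. There is an open normal subgroup $U_0$ of the geometric Galois group of $\dot E$ such that any set of coset representatives has the same linear span in ${\rm End}(\mathbb V)$ as the whole group. For large $n$, the Chebotarev theorem shows that every $U_0$--coset of degree $n$ contains a Frobenius element of a place outside $S$ that is split over $\dot F$. So, in ${\rm End}(\mathbb V)$, each $g$ of large degree is a linear combination of such Frobenius elements {\it of the same degree}.

Apply this to an element $g$ of the local group $W_E$. By (1) and \ref{par}.(2), there is a spherical function $h$ at split places outside $S$ that acts like $z=z_{g,V}$ on all the above representations of $G'$. At the same time, its transfer acts like $z^\bH$ on those of each $H$. Therefore $z*f$ and $h*f$ have the same automorphic kernel, and likewise on each $H$. The identity \ref{stab}.(1) for $h*f$ is then \ref{stab}.(2). The same argument applies to products. So $\Phi_{z,\bH}(\gamma)=0$ for every product $z=\prod_iz_{g_i,V_i}$ in which the degrees of the $g_i$ are large in terms of the $V_i$.

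By \ref{ell}.(1), $\Phi_{z,\bH}(\gamma)$ is a linear function of the values of $z$ at finitely many parameters. Replace $g_i$ by $g_i{\rm Fr}^n$. By the Cayley--Hamilton theorem, we get a linear recurrence in $n$ with non--zero constant term. The vanishing therefore extends to all degrees. This proves (i).\hfill$\square$

\subsection{Parameters with large image}\label{big}
Hecke eigenvalues determine a global parameter only element by element, which does not in general imply conjugacy \cite{La}. We impose local conditions under which it does.

Call $t\in\hT$ {\it generic} if it has prime order $n>|W|$ and the roots take distinct values, different from $1$, on it. In an adjoint group, every non--trivial power of such an element has centralizer $\hT$.

\begin{lem1}
Let $\hG$ be adjoint, $s\in\hT$ of finite order, and $\hH$ the connected centralizer of $s$. Let $\rho,\rho'$ be semisimple global parameters with values in $\hG\rtimes\Gamma$, such that $\rho(g)$ and $\rho'(g)$ have $\hG$--conjugate semisimple parts for all $g$. Suppose that the Zariski closure $\cG$ of the image of $\rho$ centralizes $s$, and contains $\hH_{\rm der}$ and a generic $t\in\hT$. Then $\rho$ and $\rho'$ are conjugate.
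\end{lem1}

\begin{proof}
The two parameters are isomorphic in every linear representation. So $\rho'=j\circ\rho$ for an algebraic embedding $j$ of $\cG$ that preserves semisimple $\hG$--classes. After conjugation, $j(t)=t$.

Let $x\in\cG\cap\hT$. Then $j(x)\in\hT$, and for each $i$ there is $w_i\in W$ with $j(x)t^i=w_i(xt^i)$. As $n>|W|$, two of $w_0,\dots,w_{n-1}$ coincide. Their common value fixes a non--trivial power of $t$, so it is $1$, and $j(x)=x$. The root spaces are eigenspaces of $t$, so $j$ preserves each root subgroup of $\hH$. After conjugation by $\hT$, the map $j$ is the identity on $\cG_0=\cG\cap\hH$. Thus $j(g)=c(g)g$, where $c$ is a cocycle with values in the centralizer $Z(\hH)$ of $\cG_0$.

Represent $s$ by a point of a closed alcove. The nodes of the extended Dynkin diagram split into a basis of the roots of $\hH$ and a complementary set $J$, which $\cG/\cG_0$ permutes. Let $C$ be the set of components of the diagram. The roots $\alpha_i$ for $i\in J$ give an equivariant exact sequence
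$$
1\to Z(\hH)\to\Gm^J\to\Gm^C\to1.
$$
On each component the last map is $\prod x_i^{m_i}$, where the $m_i>0$ are the marks. It is surjective on invariants. So it suffices to show that $c$ is a coboundary in $\Gm^J$.

For $i\in J$, let $V_i\subset\check{\mathfrak g}$ be the $\hH$--module with lowest weight $\alpha_i$. It is irreducible under $\cG_0$, and occurs once because $t$ is generic. An isomorphism from ${\rm Ad}$ to ${\rm Ad}\circ j$ therefore acts on $V_i$ by a scalar $b_i$. The intertwining relation gives $\alpha_{gi}(c(g))=b_{gi}/b_i$, as required.
\end{proof}

From now on $\tau=1$. As $G_{\rm der}$ is simply connected, we may identify $\cH$ with $^LH$. Fix $t\in\hT$ of order $n$, generic for $G^+$. In (iii) we take $G^+=G$. Choose a place $u$ that splits in $K$ and whose residue field contains the $n$--th roots of unity.

Let $f_u$ be a Labesse elementary function as in \cite[2.1]{LM}, for the depth zero character whose inertial parameter has image generated by $t$. It is supported on split regular elements. Its transfer to a non--split endoscopic group is zero. Its transfer to a split one is a sum of elementary functions for Weyl conjugate characters, by the calculation of \cite[2.2]{LM}. Traces of these functions are read from Jacquet modules. So a representation on which one of them has non--zero trace has a parameter whose image contains a conjugate of $t$.

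\begin{lem2}
Let $\bH$ be an elliptic global datum, possibly with $H=G$, and let $\rho$ be a semisimple global parameter with values in $\cH$. Suppose that:
\begin{itemize}
\item at $w_1$, $\rho$ is cuspidal as a parameter of $G$;
\item at $w_2$, its Frobenius weights on $\check{\mathfrak g}$ are those of the Steinberg parameter of $H$;
\item its image contains a conjugate of $t$.
\end{itemize}
Then the Zariski closure of its image contains $\hH_{\rm der}$.
\end{lem2}

\begin{proof}
The first condition makes $\rho$ irreducible. So ${\rm Ad}\circ\rho$ is pure of weight zero \cite{LL}, as in \cite{GHS}. By \cite[1.8.4]{De}, the weights at $w_2$ come from an $\mathfrak{sl}_2$--triple through the monodromy operator $N\in\check{\mathfrak h}$. Among the nilpotent orbits of $\check{\mathfrak h}$, the neutral element has strictly largest norm for the regular one. So $N$ is regular.

The Lie algebra of the Zariski closure is reductive and stable under a generic element. It is therefore a sum of root spaces and a toral part, and its roots form a closed subsystem. A proper closed subsystem is centralized by a semisimple element that is not central in $\hH$, which is impossible for a regular $N$.
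\end{proof}

We need one more local fact.
\begin{enumerate}
\item[(1)] For an elliptic local datum, possibly with $H=G$, some supercuspidal representation of $H(F)$ has a parameter that is cuspidal for $G$.
\end{enumerate}
To see this, take an elliptic maximal torus $T\subset H$, split by $L/F$, and an $L$--embedding $^LT\to{^LH}$. For $x\in W\smallsetminus\{1\}$, the image of $T(\mathfrak o_L)$ under $N_{L/F}\circ(1-x)$ is infinite. A group is not a finite union of cosets of subgroups of infinite index. So some character of $T(F)$ gives a parameter $\lambda$ such that $\lambda|_{I_L}$ has trivial stabilizer in $W$. The centralizer of $\lambda(I_F)$ then lies in $\hT$. Every extension of $\lambda|_{I_F}$ acts on $\hT$ as $\lambda$ does, and so is cuspidal for $G$. Now apply \ref{par}.(3) to $H$.

\subsection{Proof of (iii)}
Let $f_v$ be unstable, and take $f_u$ as in \ref{big}. Let $f_{w_1}$ be a coefficient, non--zero at $1$, of a representation of $G(F)$ as in \ref{big}.(1). Let $f_{w_2}$ be the Euler--Poincar\'e function. We truncate both functions to the common kernel of the unramified characters. Neither is unstable, by lemma 2 of \ref{ell}. Let $f_w$ be elliptic, with orbital integrals constant on stable classes.

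Then $J(f)$ is a sum of stable orbital integrals, so it is zero. Because of $f_{w_1}$, it is also the trace of $f$ on the cusp forms:
$$
\sum_\Pi m(\Pi)\tr\Pi(f)=0.
$$
This remains true with any function at $w_2$ and any spherical functions outside $S$. So the partial sum over the $\Pi$ with given Hecke eigenvalues and given component at $w_2$ is zero.

We claim that the contributing terms of one partial sum have the same global parameter. By lemmas 2 and 1 of \ref{big}, two such parameters differ by a cocycle $c$ with values in $Z(\hG)$. On $W_K$, each irreducible representation of $\hG$ gives the same representation for both parameters. The Zariski closure of the image contains $\hG_{\rm der}$, so Schur's lemma shows that $c$ is trivial on $W_K$. Thus $c$ comes from $\Gamma$.

At $w_2$, the common parameter is a twist of the Steinberg parameter. An element conjugating it to its twist by $c$ centralizes its regular real part, so lies in $\hT$. Hence $c$ is trivial in $H^1(\Gamma,\hT)$. As $\hT_{\rm ad}^\Gamma$ is connected, $c$ is trivial in $H^1(\Gamma,Z(\hG))$. This proves the claim.

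So any $z\in\cZ(G)$ acts at $v$ by a single scalar on each partial sum, and $J(z*f)=0$. By weak approximation, choose $\gamma\in G(\dot F)$ close to a given regular element at $v$, elliptic at $w$, and with non--zero stable orbital integrals at $w_1,w_2,u$. Isolating its stable class as in \ref{stab}, we find that the stable orbital integral of $z*f_v$ at $\gamma$ is zero. This proves (iii), and with it corollary 1 of \ref{center}.\hfill$\square$

\subsection{Proof of (ii)}
Fix an elliptic local datum $\bH$ and globalize it. Let $\Theta_1$ be the stable character $\Theta_\lambda$ of $H(F)$ attached to a parameter as in \ref{big}.(1), and let $\Theta_2$ be the Steinberg character. By \ref{endo}.(2), their $\Aut(\bH)$--averages do not vanish on the elliptic set. So there are elliptic functions $f_1,f_2$ on $G(F)$ with $\Theta_i(f_i^\bH)\neq0$.

Put
$$
z_1(\lambda)=\det\bigl(1-\lambda({\rm Fr})\,|\,\check{\mathfrak g}_{\rm der}^{\lambda(I_F)}\bigr).
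$$
This function is non--zero exactly on the cuspidal parameters. On any finite set of components it agrees with an element of $\cZ_F$. Let $z_2$ be a polynomial in the traces on $\check{\mathfrak g}$ with the following values. It equals $1$ at the Steinberg parameter of $H$. It equals $0$ at each parameter with a different adjoint representation on which some transfer of $f_2$ has a non--zero trace. This is possible by \ref{ell}.(1).

Put $f_{w_i}=z_i*f_i$. By (i), its transfers are the $z_i^{\bH'}*f_i^{\bH'}$. Those for $\bH$ are not unstable, as $\Theta_i$ does not vanish on them. Take $f_u$ as in \ref{big}. By weak approximation, choose $\gamma\in H(\dot F)$ close to a given elliptic element at $v$, elliptic at $w$, and with non--zero stable orbital integrals at $w_1,w_2,u$. Choose the remaining $f_y$ as in \ref{stab}.(3), with $f_w$ transferring to no local datum other than $\bH$. Every contributing global datum $\bH'$ then has dual group $\hH$.

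Because of $z_1$, all the terms of \ref{stab}.(1) are traces on cusp forms. Varying the spherical functions, we obtain an identity
$$
\sum_{\Pi\mapsto c}m(\Pi)\tr\Pi(f)=\sum_{\bH'}\iota(\bH')\sum_{\pi\mapsto c}m(\pi)\tr\pi(f^{\bH'})\leqno(1)
$$
for each system $c$ of Hecke eigenvalues of $G$ and each elliptic $f_v$. We show that (1) remains true when $z$ is applied at $v$.

Suppose that some $\pi\mapsto c$ has non--zero traces at $w_1$, $w_2$ and $u$. Its global parameter $\rho$ satisfies the conditions of lemma 2 of \ref{big}. In the adjoint group of $\check G^+$, the image of $\hH$ is the connected centralizer of an element of finite order commuting with $\rho$: multiply the endoscopic element by a generic torsion point of the identity component of $Z(\hG)^\Gamma$. By the Chebotarev theorem and lemma 1 of \ref{big}, all the representations in (1) have the same global parameter in $^L(G^+_{\rm sc})$. So $z$ multiplies both sides of (1) by the same scalar.

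Otherwise the right hand side of (1) is zero, whatever the functions at $v$. The left hand side, as a function of $f_v$, is a virtual character by \ref{par}.(3), and it vanishes on all elliptic functions. By \ref{ell}.(2), it vanishes on the cuspidal function $z*f_v$.

Summing over $c$ gives \ref{stab}.(2), and \ref{stab}.(3) gives (ii). This completes the proof of the proposition of \ref{center}, and hence of the theorem.\hfill$\square$

\end{document}
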